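\documentclass[11pt]{article}
\usepackage[margin=28mm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\setlist{itemsep=0ex}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title{\bf\Large Optimal Clustered Coloring of Graphs with Bounded Degree:\\ Layered Treewidth, Surfaces and Excluded Minors}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A coloring has clustering $\eta$ if no monochromatic component has more than $\eta$ vertices. We prove that graphs with layered treewidth $w$ and maximum degree $\Delta$ are 3-colorable with clustering $O(w\Delta)$, and that this is optimal in both parameters. The earlier bounds were $O(w^{19}\Delta^{37})$, by Liu and Wood, and $O(w^3\Delta^2)$, by Dujmovi\'c, Esperet, Morin, Walczak and Wood. For any fixed number $c\geq3$ of colors, the optimal clustering is $\Theta(w\Delta^{1/(c-2)})$. We also determine the optimal clustering with three colors in two related settings. It is $\Theta(\sqrt\Delta)$ for planar graphs and graphs on any fixed surface, where the previous bound was $O(\Delta^2)$. It is $\Theta(\Delta)$ for $K_t$-minor-free graphs with $t\geq5$ fixed, where the previous bound was $O(\Delta^5)$.
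\end{abstract}

\section{Introduction}

In this paper a \emph{coloring} of a graph\footnote{Graphs are finite and simple. For a vertex set or subgraph $X$, let $N(X)$ be the set of vertices outside $X$ with a neighbor in $X$, and let $N[X]$ consist of $N(X)$ and the vertices of $X$. For a real function $f$ on the vertices, $f(X)$ is the sum of $f$ over $X$. We write $\N=\{1,2,\dots\}$, $\N_0=\N\cup\{0\}$, $[m,n]=\{m,\dots,n\}$ and $[n]=[1,n]$.} may give adjacent vertices the same color. The components of the subgraphs induced by the color classes are the \emph{monochromatic components}, and the coloring has \emph{clustering} $\eta$ if each of them has at most $\eta$ vertices. The subject is surveyed in \cite{Survey}. For several important classes of bounded-degree graphs, three colors are known to suffice for bounded clustering. We determine how small that clustering can be.

Answering a question of Kleinberg et al.~\cite{KMRV}, Esperet and Joret~\cite{EJ} showed that planar graphs with maximum degree $\Delta$ have 3-colorings with clustering $\Delta^{O(\Delta)}$, and they extended this to every surface. Liu and Wood~\cite{LW} found the first polynomial bound, $O(\Delta^{37})$. Dujmovi\'c, Esperet, Morin, Walczak and Wood~\cite{DEMWW} lowered it to $O(\Delta^2)$, and asked for the best possible function for planar graphs. The following theorem answers their question up to a constant factor.

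\begin{theorem}\label{surface}
For fixed $g$, graphs with Euler genus at most $g$ and maximum degree at most $\Delta$ are 3-colorable with clustering $O(\sqrt\Delta)$. Some planar graphs with maximum degree at most $\Delta$ require clustering $\Omega(\sqrt\Delta)$.
\end{theorem}

The bounds in \cite{LW,DEMWW} were proved in the wider setting of layered treewidth. A \emph{tree-decomposition} of $G$ consists of a tree $T$ and \emph{bags} $X_t\subseteq V(G)$ for $t\in V(T)$, such that each edge has both ends in some bag, and the nodes whose bags contain any given vertex form a non-empty subtree. For $e=tt'\in E(T)$, write $X_e:=X_t\cap X_{t'}$. A \emph{layering} of $G$ is a function $\lambda:V(G)\to\Z$ that changes by at most 1 along each edge. Its \emph{layers} are the sets $\lambda^{-1}(i)$. It has \emph{width} at most $w$ if $G$ has a tree-decomposition in which each bag has at most $w$ vertices in each layer. The \emph{layered treewidth} of $G$, introduced in \cite{DMW,Shahrokhi}, is the least width of a layering.

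For layered treewidth $w$ and three colors, Liu and Wood~\cite{LW} obtained clustering $O(w^{19}\Delta^{37})$. Dujmovi\'c et al.~\cite{DEMWW} obtained $O(w^3\Delta^2)$, which to our knowledge is the best previous bound. Our main result gives the correct order of magnitude for every number of colors from three upwards.

\begin{theorem}\label{main}
For fixed $c\geq3$, graphs with layered treewidth at most $w$ and maximum degree at most $\Delta$ are $c$-colorable with clustering $O(w\Delta^{1/(c-2)})$. In particular, they are 3-colorable with clustering $O(w\Delta)$.
\end{theorem}

\begin{theorem}\label{lower}
For each $c\geq3$ there exist $\delta>0$ and $\Delta_0$ such that for all integers $w>c/2$ and $\Delta\geq\Delta_0$, some graph with layered treewidth at most $w$ and maximum degree at most $\Delta$ has no $c$-coloring with clustering less than $\delta w\Delta^{1/(c-2)}$.
\end{theorem}

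The condition $w>c/2$ is necessary. Each layer is properly $w$-colorable, so the whole graph is properly $2w$-colorable.

Graphs of Euler genus $g$ have layered treewidth at most $2g+3$ \cite{DMW}. For $g,k\in\N$, the layered treewidth is $O(gk)$ for $(g,k)$-planar graphs and $(g,k)$-map graphs \cite{DEW}, and also for $(g,k)$-string graphs \cite{DJMNW}, which have maximum degree at most $k$; see \cite{LW} for the definitions. So Theorem~\ref{main} improves each of the applications in \cite{LW}.

\begin{corollary}\label{examples}
Let $g,k,\Delta\in\N$. A graph with maximum degree at most $\Delta$ is 3-colorable with clustering $O(g\Delta)$ if it has Euler genus at most $g$, and with clustering $O(gk\Delta)$ if it is $(g,k)$-planar or a $(g,k)$-map graph. Every $(g,k)$-string graph is 3-colorable with clustering $O(gk^2)$.
\end{corollary}

Graphs excluding a fixed minor can have unbounded layered treewidth. Liu and Oum~\cite{LO} proved that they are nevertheless 3-colorable with clustering bounded in terms of $\Delta$, and Dujmovi\'c et al.~\cite{DEMWW} obtained the bound $O(\Delta^5)$. The lemma behind Theorem~\ref{main} leads to the optimal bound here too.

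\begin{theorem}\label{minor}
For a fixed graph $H$, the $H$-minor-free graphs with maximum degree at most $\Delta$ are 3-colorable with clustering $O(\Delta)$. Some $K_5$-minor-free graphs with maximum degree at most $\Delta$ require clustering $\Omega(\Delta)$.
\end{theorem}

Section~\ref{MainProof} proves Theorem~\ref{main} from first principles, and Section~\ref{LowerBounds} proves all the lower bounds. The upper bound in Theorem~\ref{surface} (Section~\ref{Surfaces}) uses a qualitative theorem of Dvo\v r\'ak~\cite{Dvorak}. The upper bound in Theorem~\ref{minor} (Section~\ref{Minors}) uses the graph minor structure theorem.

\section{The Main Proof}\label{MainProof}

The plan is to supplement the layering by a second coordinate $\phi$, whose level sets we call \emph{columns}. A connected subgraph inside one column and a few layers will be small, and we then color in a brick pattern.

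Within a single layer, the columns come from the familiar construction of tree-partitions \cite{DO,ADOV}, which grows a set by alternately adding its neighbors and adding separators. The difficulty with many layers is that separators added for one layer call for further separators in the next layer, and so on indefinitely. We therefore let every layer take all the others into account, discounting a layer at distance $|a|$ by the factor
\[\kappa(a):=(1+|a|)^{-2}.\]
We use the following standard properties of this function:
\begin{equation}\label{kernel}
\sum_{a\in\Z}\kappa(a)\leq3,\qquad \kappa(a+b)\leq(1+|b|)^2\kappa(a),\qquad \sum_{a+b=n}\kappa(a)\kappa(b)\leq24\kappa(n).
\end{equation}
For the third, note that $|a|$ or $|b|$ is at least $|n|/2$, so $\kappa(a)\kappa(b)\leq4\kappa(n)(\kappa(a)+\kappa(b))$. This property, which fails for exponential discounting, is what controls the interaction between layers.

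The next lemma cuts a tree into light pieces without using too many cuts in any one place. For a subtree $I$ of $T$, let $\partial I$ be the set of edges of $T$ with exactly one end in $I$.

\begin{lemma}\label{cut}
Let $T$ be a tree with maximum degree at most 3, and let $\mu:V(T)\to\mathbb R$ satisfy $0\leq\mu\leq1$. For a subtree $I$, let $\|I\|:=\mu(I)+|\partial I|$. Then there exists $F\subseteq E(T)$ such that $\|J\|\leq4$ for every component $J$ of $T-F$, and $|F\cap E(I)|\leq6\|I\|$ for every subtree $I$.
\end{lemma}

\begin{proof}
The set $E(T)$ has the first property; let $F$ be a minimal set that has it. If an edge of $F$ joins components $J,J'$ of $T-F$, then $\|J\|+\|J'\|-2>4$ by minimality. In particular, $\|J\|>2$.

Let $I$ be a subtree with $n:=|F\cap E(I)|\geq1$. Summing over the $n+1$ components $P$ of $I-F$ gives $\sum_P(\|P\|-2)=\|I\|-2$. Call $P$ \emph{inner} if it is incident with no edge of $\partial I$. An inner component is a component of $T-F$, and any other component has $|\partial P|\geq2$. So every term of the sum is non-negative.

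Each $P$ is incident with at most four edges of $F$. Hence at least $n-4|\partial I|$ edges of $F$ join two inner components, and for each such edge the two corresponding terms add up to more than 2. Thus $2(n-4|\partial I|)\leq4\|I\|$, which gives $n\leq6\|I\|$.
\end{proof}

We now construct the columns. The function $f$ below is needed only in Section~\ref{Minors}. For $r>1$ we split neighborhoods gradually over several rounds, an idea reminiscent of the embeddings of Bhatt et al.~\cite{BCLR}.

\begin{lemma}\label{columns}
Let $r,s,w,\Delta\in\N$ with $\Delta\geq2$, and let $d:=\Delta^{1/r}$. Let $G$ be a graph with maximum degree at most $\Delta$ and a layering $\lambda$ of width at most $w$. Let $f:V(G)\to\mathbb R$ satisfy $0\leq f\leq1$. Then there exists $\phi:V(G)\to\N_0$ with the following properties, where the implied constants depend only on $s$.
\begin{enumerate}[label=\rm(\alph*)]
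\item $|\phi(u)-\phi(v)|\leq r$ for every edge $uv$.
\item If $f(v)=1$ then $\phi(v)=0$, and if $f(v)\geq1/d$ then $\phi(v)\leq1$. Also, $|\phi^{-1}(0)|=O(f(G)+1)$.
\item Let $j\geq1$, and let $C$ be a connected subgraph contained in $\phi^{-1}(j)$ and in $s$ consecutive layers. Then $|V(C)|=O(wd)$ and $f(C)=O(w)$, and the set $N^-(C):=\{v\in N(C):\phi(v)<j\}$ has size $O(w)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take a tree-decomposition $(T,(X_t))$ witnessing the width of $\lambda$. By duplicating bags, we may assume that $T$ has maximum degree at most 3. For each vertex $v$, fix a node $\rho(v)$ whose bag contains $v$. For $i\in\Z$, a non-negative function $h$ on $V(G)$ and a subtree $I$, define
\[L_i(h,I):=|\partial I|+\frac1{3w}\sum_{v:\,\rho(v)\in V(I)}\kappa(i-\lambda(v))\,h(v).\]
In this notation, a set of vertices stands for its indicator function.

By \eqref{kernel}, the sum of $\kappa(i-\lambda(v))$ over any bag is at most $3w$. Let $X_I:=\bigcup_{t\in V(I)}X_t$, and call $\bigcup_{e\in\partial I}X_e$ the \emph{border} of $I$. A vertex of $X_I$ that also lies in a bag outside $I$ is in the border. So for $0\leq h\leq1$,
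\begin{equation}\label{count}
\sum_{v\in X_I}\kappa(i-\lambda(v))\,h(v)\leq3w\,L_i(h,I).
\end{equation}

\emph{Adding neighbors.} Let $U\subseteq V(G)$. Suppose that $v\in N[U]$, that $\rho(v)\in V(I)$, and that $v$ is not in the border of $I$. Then $v$ is equal or adjacent to some $u\in U\cap X_I$, and $\kappa(i-\lambda(v))\leq4\kappa(i-\lambda(u))$. By \eqref{count},
\begin{equation}\label{nbrs}
L_i(N[U],I)\leq2|\partial I|+4(\Delta+1)L_i(U,I)=O(\Delta)\,L_i(U,I).
\end{equation}

\emph{Adding separators.} Let $0\leq h\leq1$. Each node contributes at most 1 to the second term of $L_i(h,I)$, so Lemma~\ref{cut} applies with $\|I\|=L_i(h,I)$. Let $F_i(h)$ be the resulting set of edges, and let
\[S(h):=\bigcup_{a\in\Z}\ \bigcup_{e\in F_a(h)}\{v\in X_e:\lambda(v)\in[a,a+s-1]\}.\]
Each pair $(a,e)$ contributes at most $sw$ vertices. Thus
\begin{equation}\label{size}
|S(h)|\leq6sw\sum_aL_a(h,T)\leq6s\,h(G).
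\end{equation}
A vertex $v$ contributed by $(a,e)$ has $\kappa(i-\lambda(v))\leq s^2\kappa(i-a)$. If moreover $\rho(v)\in V(I)$ and $v$ is not in the border of $I$, then $e\in E(I)$. Hence, by Lemma~\ref{cut} and \eqref{kernel},
\begin{align}
L_i(S(h),I)&\leq2|\partial I|+\frac{s^3}{3}\sum_a\kappa(i-a)\,|F_a(h)\cap E(I)|\notag\\
&\leq2|\partial I|+2s^3\sum_a\kappa(i-a)\,L_a(h,I)\ \leq\ 50s^3L_i(h,I).\label{seps}
\end{align}

\emph{The columns.} Let $h_0:=\max\{f,1/|V(G)|\}$, and for $j\geq0$ let
\[U_j:=h_j^{-1}(1)\cup S(h_j),\qquad h_{j+1}:=\min\bigl\{1,\ d\,h_j+\mathbf 1_{U_j}+d^{1-r}\mathbf 1_{N[U_j]}\bigr\}.\]
Then $U_0\subseteq U_1\subseteq\cdots$. Since $h_0>0$ and $d>1$, every vertex $v$ lies in some $U_j$. Let $\phi(v)$ be the least such $j$.

If $v\in N[U_j]$, then $h_{j+1}(v)\geq d^{1-r}$ and so $h_{j+r}(v)=1$. This proves (a). Property (b) follows from the definitions and \eqref{size}.

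Since $d^{1-r}\Delta=d$, inequalities \eqref{nbrs} and \eqref{seps} show that for all $i,j$ and every subtree $I$,
\begin{equation}\label{growth}
L_i(U_j,I)=O(1)\,L_i(h_j,I),\qquad L_i(h_{j+1},I)=O(d)\,L_i(h_j,I).
\end{equation}
Let $C$ be as in (c), with its layers in $[i,i+s-1]$. Since $C$ avoids $S(h_{j-1})$, it avoids $X_e$ for each $e\in F_i(h_{j-1})$. As $C$ is connected, all nodes whose bags meet $C$ lie in one component $J$ of $T-F_i(h_{j-1})$. So $N[C]\subseteq X_J$ and $L_i(h_{j-1},J)\leq4$. By \eqref{growth}, $L_i(U_{j-1},J)=O(1)$ and $L_i(U_j,J)=O(d)$.

Every $v\in N[C]$ has $\kappa(i-\lambda(v))\geq(s+1)^{-2}$. Also $V(C)\subseteq U_j$, $f\leq h_{j-1}$ and $N^-(C)\subseteq U_{j-1}$. Applying \eqref{count} with $I=J$ to $U_j$, $h_{j-1}$ and $U_{j-1}$ gives the three bounds in (c).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
We may assume that $\Delta\geq2$. Apply Lemma~\ref{columns} with $r=c-2$, $s=c-1$ and $f=0$. For each vertex $v$, let $n(v)$ be the integer in $[\lambda(v),\lambda(v)+c-2]$ that is congruent to $\phi(v)$ modulo $c-1$. Give $v$ the color $n(v)\bmod c$.

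Let $uv$ be a monochromatic edge. Since $|n(u)-n(v)|\leq c-1$, we have $n(u)=n(v)$. So $\phi(u)\equiv\phi(v)\pmod{c-1}$, and $\phi(u)=\phi(v)$ by (a). Thus $n$ and $\phi$ are constant on each monochromatic component, which therefore lies in one column and in $c-1$ consecutive layers. By (b) and (c), it has $O(w\Delta^{1/(c-2)})$ vertices.
\end{proof}

\section{Lower Bounds}\label{LowerBounds}

The following construction attaches the standard examples of clustered coloring (see \cite{Survey}) to the faces of a triangular grid.

\begin{lemma}\label{base}
For fixed $c\geq3$ and every $m\in\N$, there is a graph $G_m$ with layered treewidth at most $\lfloor c/2\rfloor+1$ and maximum degree $O(m^{c-2})$ that has no $c$-coloring with clustering $m$. If $c=3$, then $G_m$ is $K_5$-minor-free.
\end{lemma}

\begin{proof}
Let $R_0$ be the empty graph. Form $R_k$ by adding a dominating vertex to $R_{k-1}$ and taking $cm$ disjoint copies of the result. Start with the triangular grid on $\{x\in\N_0^3:x_1+x_2+x_3=3m\}$. For each small triangle, add a copy of $R_{c-2}$ completely joined to it. The resulting graph $G_m$ has maximum degree $O(m^{c-2})$. For $c=3$ it is obtained by gluing planar graphs along triangles, so it has no $K_5$ minor.

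Layer the grid by $x_1$, and use the bags $\{x:x_2\in\{j,j+1\}\}$, which have at most two vertices per layer. The copy of $R_{c-2}$ at a triangle $Q$ is the closure of a rooted forest with $c-2$ levels. Extend the tree-decomposition along this forest, using bags that consist of $Q$, a vertex and its ancestors. Put the levels alternately in the two layers meeting $Q$, starting with the layer that has one vertex of $Q$. Each bag then has at most $\lceil(c+1)/2\rceil=\lfloor c/2\rfloor+1$ vertices per layer.

Suppose that $G_m$ has a $c$-coloring with clustering $m$. On each monochromatic component of the grid, some coordinate $x_i$ is positive throughout; label its vertices $i$. By Sperner's lemma, some small triangle has three labels, and hence three colors.

Now let $3\leq k\leq c$, and let $K$ be a $k$-clique with $k$ colors that is completely joined to a copy of $R_{c+1-k}$. Fewer than $cm$ vertices of this copy have a color used on $K$. So one of its $cm$ roots has a new color, giving a $(k+1)$-clique with $k+1$ colors that is completely joined to a copy of $R_{c-k}$. Eventually we find $c+1$ colors, a contradiction.
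\end{proof}

The case $c=3$ is the lower bound in Theorem~\ref{minor}. To gain a factor of $w$ while increasing the degree only by a constant factor, we replace each vertex by an expander.

\begin{proof}[Proof of Theorem~\ref{lower}]
Let $q:=\lfloor w/(\lfloor c/2\rfloor+1)\rfloor\geq1$ and $\varepsilon:=1/(3c)$. For $A,B\subseteq[q]$ of size at least $\varepsilon q$, a random permutation $\pi$ of $[q]$ has $\pi(A)\cap B=\emptyset$ with probability at most $(1-\varepsilon)^{\varepsilon q}\leq e^{-\varepsilon^2q}$. Since $4^qe^{-2q}<1$, there is a set $\Pi$ of at most $2/\varepsilon^2$ permutations such that every such pair $A,B$ has $\pi(A)\cap B\neq\emptyset$ for some $\pi\in\Pi$.

Define $G$ on $V(G_m)\times[q]$ by joining $(u,x)$ to $(v,\pi(x))$ whenever $v\in N[u]$ and $\pi\in\Pi$, discarding loops. Then $G$ has layered treewidth at most $w$ and maximum degree $O(m^{c-2})$. For large $\Delta$ we can thus take $m=\Omega(\Delta^{1/(c-2)})$.

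Consider a $c$-coloring of $G$. In each fiber $\{v\}\times[q]$, some color appears at least $3\varepsilon q$ times. These vertices induce a subgraph having a component $C_v$ of size at least $\varepsilon q$, since otherwise they could be split into two sets of size at least $\varepsilon q$ with no edge between them. Give $v$ the color of $C_v$. For each edge $uv$ of $G_m$, some edge of $G$ joins $C_u$ to $C_v$. By Lemma~\ref{base}, $G$ has a monochromatic component with more than $\varepsilon qm=\Omega(w\Delta^{1/(c-2)})$ vertices.
\end{proof}

The lower bound in Theorem~\ref{surface} is a variant of the usual fan example. Take a path on $m+1$ vertices, and for each of its edges $uv$, add a path on $3m^2$ vertices completely joined to $u$ and $v$. This graph is planar, with maximum degree at most $6m^2+2$. In a 3-coloring with clustering $m$, some edge $uv$ of the first path has two colors. At most $2m-2$ vertices of the attached path have one of these colors, and the rest form at most $2m-1$ monochromatic subpaths. So $3m^2\leq2m-2+(2m-1)m$, which is false.

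\section{Surfaces}\label{Surfaces}

This section proves the upper bound in Theorem~\ref{surface}. Let $P''_t$ consist of a $t$-vertex path and two further vertices, the \emph{poles}, each adjacent to the whole path. A graph is \emph{$P''_t$-free} if it has no such subgraph. Dvo\v r\'ak showed that, on a fixed surface, these graphs are the only obstruction to bounded clustering with three colors.

\begin{theorem}[\cite{Dvorak}]\label{dvorak}
For every surface $\Sigma$ and $t\in\N$ there exists $\eta$ such that every $P''_t$-free graph embeddable in $\Sigma$ is 3-colorable with clustering $\eta$.
\end{theorem}

We cut the graph along triangles, shorten the long copies of $P''_t$ in each piece, and apply Theorem~\ref{dvorak}. Cutting along triangles and treating stacked triangles separately are also features of \cite{Dvorak}. The new ingredient is the accounting that gives $\sqrt\Delta$: long paths are broken about every $\sqrt\Delta$ vertices, and each monochromatic component pays for such breaks around only boundedly many vertices.

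Fix a surface $\Sigma$ of Euler genus $g$. We may assume that $\Sigma$ is not the sphere, since planar graphs embed in every surface. Implied constants in this section depend only on $g$. A \emph{triangle} is a 3-cycle bounding a disc. It is \emph{rainbow} if it has three colors. A \emph{center} of a triangle is a vertex inside it adjacent to all three of its vertices; there is at most one.

\begin{lemma}\label{extend}
For each $t\geq4$ there exists $\eta$ with the following property. Let $Q$ be a $P''_t$-free plane graph with outer triangle $abc$ and at least one inner vertex. Let $abc$ be colored so that it is not rainbow or has no center. Then this coloring extends to a 3-coloring of $Q$ with clustering $\eta$ such that:
\begin{enumerate}[label=\rm(\roman*)]
\item if $abc$ is not rainbow, then no monochromatic component has both an inner and an outer vertex;
\item if $abc$ is rainbow, then $\{a\}$ and $\{b\}$ are monochromatic components, and if a triangle $abc'$ bounds an inner face then $c$ and $c'$ are in different monochromatic components.
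\end{enumerate}
\end{lemma}

\begin{proof}
For $n\geq4$, every vertex cut of size at most 3 in $P''_n$ consists of both poles and an internal vertex of the path. Both sides of such a cut contain a vertex adjacent to the whole cut. So gluing two $P''_n$-free graphs along an edge gives a $P''_n$-free graph. The same holds for gluing along a 3-clique that has no common neighbor in one of the two graphs.

Let $\eta\geq3$ be given by Theorem~\ref{dvorak} for planar $P''_{7t}$-free graphs. We first show:
\begin{quote}
$(*)$ If $xy$ is an edge of a planar $P''_{7t}$-free graph $J$, then $J$ has a 3-coloring with clustering $\eta$ in which $\{x\}$ and $\{y\}$ are monochromatic components.
\end{quote}
Take a path on $\eta+1$ vertices, and glue $2\eta$ copies of $J$ along $xy$ to each of its edges. The result is planar and $P''_{7t}$-free, so it has a 3-coloring with clustering $\eta$. Some edge of the path has two colors. The components of its ends have at most $2\eta-2$ other vertices, so some copy of $J$ at this edge contains none of them. This proves $(*)$.

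For (i), contract the set $Z$ of outer vertices with the repeated color to a vertex $z$. The resulting graph is $P''_{7t}$-free. Indeed, since $Q$ is $P''_t$-free, a copy of $P''_{7t}$ must have $z$ as a pole. Split its path into seven $t$-vertex subpaths. None is dominated by one vertex of $Z$, so each has two neighbors in $Z$. Three of them share two such neighbors, and with the other pole this gives a $K_{3,3}$ minor in $Q$, which is impossible. Now apply $(*)$ to the edge from $z$ to the other outer vertex, or to a new leaf if $|Z|=3$, and permute the colors.

For (ii), if there is no inner face $abc'$, apply $(*)$ to $Q$ and $ab$. Otherwise take $\eta$ copies of $Q$, and paste each into the face $abc'$ of the previous one, keeping $a$ and $b$ fixed. Since $abc$ has no center, the result is $P''_t$-free. Apply $(*)$ to it and the edge $ab$. The $\eta+1$ vertices corresponding to $c$ or $c'$ all get the third color, and some two consecutive ones are in different components. Use the coloring of the copy between them, again permuting the colors.
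\end{proof}

Let $G$ be embedded in $\Sigma$ with maximum degree at most $\Delta$, and let $d:=\lceil\sqrt\Delta\,\rceil$. The interiors of any two triangles are nested or disjoint. The \emph{root piece} is obtained from $G$ by deleting all vertices inside triangles. For a triangle $\Theta$ with a vertex inside, the \emph{piece} $Q_\Theta$ is obtained from the subgraph in its closed disc by deleting all vertices inside the other triangles in that disc. Every triangle of a piece, other than $\Theta$, bounds a face of the piece, called a \emph{cell}. Each deleted vertex lies in a cell. For the root piece, we take $\Theta$ to be empty.

Let $Q$ be a piece. Let $S$ be the set of middle vertices of the paths in those copies of $P''_5$ whose eight 3-cycles all bound cells. In such a copy, the three internal vertices of the path are surrounded by cells, so they have degree 4 and are not on $\Theta$. The poles have degree at least 5. Hence adjacent vertices of $S$ have the same poles.

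The cells along a component of $Q[S]$ cannot close up, as they would then form a sphere. So each component is a path $x_1\dots x_m$, which we call a \emph{band}. A band has four neighbors: its two poles and two \emph{ends} $x_0,x_{m+1}$. The ends have degree 4, are adjacent to both poles, and are not on $\Theta$. The poles are not both on $\Theta$, since the edge between them would lie on at least four cells. Thus a band has at most one neighbor on $\Theta$. Let $Q'$ be obtained from $Q$ by contracting each band to a vertex.

\begin{lemma}\label{short}
$Q'$ is $P''_t$-free for $t=32g+18$.
\end{lemma}

\begin{proof}
Consider a copy of $P''_n$ in $Q$ with $n\geq5$. It has $n+2$ vertices and $3n-1$ edges, so by Euler's formula at least $2n-1-g$ of its faces are discs. Its face lengths sum to $6n-2$, so at least $4(2n-1-g)-(6n-2)=2n-2-4g$ of these discs have length 3. The copy has $2n-2$ cycles of length 3, so all but $4g+1$ of them bound cells. Hence at most $4(4g+1)+4=16g+8$ vertices of its path are outside $S$.

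Suppose that $Q'$ contains $P''_t$. Contracted vertices and ends of bands have degree at most 4 in $Q'$. So the poles of this copy are uncontracted, and they are the poles of each contracted band on its path. Restoring these bands gives a copy of some $P''_n$ in $Q$. No two contracted vertices are adjacent, so its path has at least $t/2>16g+8$ vertices outside $S$, a contradiction.
\end{proof}

We color $G$ in stages. The colored vertices are partitioned into monochromatic \emph{parts}, so that adjacent vertices of the same color are in the same part. The parts are linearly ordered by \emph{age}, and they may grow. An \emph{elder} of a part $C$ is a vertex of an older part with a neighbor in $C$.

\begin{lemma}\label{piece}
Suppose that $Q$ is the root piece and nothing is colored, or that $Q=Q_\Theta$, where $\Theta$ is colored, its interior is uncolored, and $\Theta$ is not rainbow or has no center. Then the coloring and the parts extend to $Q$ so that:
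\begin{enumerate}[label=\rm(\alph*)]
\item each new part is younger than all existing parts, and has $O(d)$ vertices and $O(1)$ elders;
\item existing parts gain no elders and no vertices, except that if $\Theta$ is rainbow then the youngest part meeting $\Theta$ gains $O(d)$ vertices;
\item each rainbow cell of $Q$ has a vertex in a new part.
\end{enumerate}
\end{lemma}

\begin{proof}
Color $Q'$ with clustering $O(1)$, using Lemma~\ref{short} together with Theorem~\ref{dvorak} or Lemma~\ref{extend}. If $\Theta=abc$ is rainbow, it still has no center in $Q'$. In that case let $c$ be its vertex in the youngest part, and add the monochromatic component of $c$ to this part. The monochromatic components avoiding $\Theta$ become new parts.

Let $Q^+$ be $Q'$ plus an edge between the poles of each band. This is a union of two graphs embeddable in $\Sigma$, so its subgraphs have average degree $O(1)$. Each part has $O(1)$ vertices in $Q'$. We can therefore order the new parts, after the existing ones, so that each has $O(1)$ neighbors in $Q^+$ that lie in older parts.

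Now restore each band $x_1\dots x_m$ with $m\geq2$. Let $u,v$ be its poles, and let $x^*$ be the contracted vertex, which is removed from its part $C^*$. Parts created during this step are younger than all previous ones.
\begin{itemize}
\item Suppose that $u$ and $v$ have the same color. Color the band with the other two colors, in runs of at most two vertices, so that $x_1$ differs from $x_0$ and $x_m$ differs from $x_{m+1}$. Each run is a new part.
\item Otherwise, say that the part $C_v$ containing $v$ is younger than the part containing $u$. Put $x_d,x_{2d},\dots$ into $C_v$. If $C^*$ is not younger than $C_v$, also put $x_1$ and $x_m$ into $C_v$. Give the remaining subpaths the color missing from $u$ and $v$. A subpath containing $x_1$ or $x_m$ joins $C^*$; in this case $C^*$ contains neither pole, so it has the right color. Every other subpath is a new part.
\end{itemize}
Each end is adjacent to both $v$ and $x^*$ in $Q'$, so adjacent vertices of the same color are still in the same part.

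We check (a). A part created during restoration has $O(d)$ vertices and at most four neighbors in $Q$. Consider any other part $C$ that is new or meets $\Theta$. It gains at most $2d$ vertices for each contracted vertex that it contained, and at most $\Delta/d\leq d$ vertices of the form $x_{jd}$ for each pole that it contains. It gains $x_1,x_m$ in the role of $C_v$ only if $x^*$ was in $C$ or was an elder of $C$, which happens for $O(1)$ bands. So $C$ gains $O(d)$ vertices.

An elder of $C$ in $Q$ outside the restored bands was already a neighbor of $C$ in $Q^+$. If $C$ has an elder in a restored band, then $C$ is younger than the parts of both poles, so $C$ contained $x^*$ or an end. This happens for $O(1)$ bands, and each supplies at most four elders. This proves (a).

The only existing part that can contain a vertex inside $\Theta$ before restoration is the part of $c$ in the rainbow case. No other existing part can play the role of $C_v$, since both poles would then lie on $\Theta$. The only vertices of $Q$ in parts older than that of $c$ are $a$ and $b$, which were already its elders. This proves (b).

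Finally, a rainbow cell that avoids the new parts requires $\Theta$ to be rainbow, and has the form $abc'$ with $c'$ in the part of $c$. Since $c'$ has two neighbors on $\Theta$, it is in no band. This contradicts Lemma~\ref{extend}(ii), and proves (c).
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem~\ref{surface}]
Apply Lemma~\ref{piece} to the root piece. From then on, every uncolored vertex lies in a triangular face of the colored subgraph. Take such a face, bounded by $\Theta$. If $\Theta$ is not rainbow, apply Lemma~\ref{piece} to $Q_\Theta$.

Otherwise write $\Theta=uvx_0$, listed from the oldest part to the youngest. Let $B$ and $C$ be the parts containing $v$ and $x_0$, and say that $C$ \emph{owns} $\Theta$. Let $x_1,\dots,x_\ell$ be the longest sequence in which each $x_i$ is the center of $uvx_{i-1}$.
\begin{itemize}
\item If $\ell<2d$, put $x_1,\dots,x_\ell$ into $C$.
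\item If $\ell\geq2d$, choose $i\in[d+1,2d]$ such that at most $d$ neighbors of $u$ lie inside $ux_{i-1}x_i$. This is possible since these $d$ triangles have disjoint interiors. Put $x_1,\dots,x_{i-1}$ into $C$, and put $x_i$ into $B$. Let $y_0:=x_{i-1}$, and let $y_1,y_2,\dots$ be the longest sequence in which each $y_j$ is the center of $ux_iy_{j-1}$. There are at most $d$ such vertices; put them into $C$.
\end{itemize}
In both cases the interior of $\Theta$ is divided into triangles. Exactly one of them is rainbow. It has no center, and its youngest part is $C$. If it has a vertex inside, apply Lemma~\ref{piece} to it at once. In this whole round, $C$ gains $O(d)$ vertices and at most one elder, while $B$ gains at most one vertex and no elder. No other existing part gains a vertex or an elder.

Repeat until $G$ is colored. Every owned triangle is a cell of a piece, and by Lemma~\ref{piece}(c) its owner was created with that piece. At that moment the owner had $O(1)$ elders, two of which span an edge of the cell. An edge lies on at most two cells of a piece, so each part owns $O(1)$ triangles. Consequently each part has $O(1)$ elders at the end, and acquires $O(d)$ vertices at its creation and as an owner.

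Whenever a part gains a vertex in the role of $B$, the vertex $u$ is one of its elders, and at least $d$ neighbors of $u$ are newly colored. This happens at most $\Delta/d\leq d$ times for each elder. So every part has $O(d)$ vertices, and each monochromatic component lies in one part.
\end{proof}

\section{Excluded Minors}\label{Minors}

This section proves the upper bound in Theorem~\ref{minor}. A graph $K$ is \emph{$k$-nearly embedded} if $K=G_0\cup G_1\cup\dots\cup G_p$ with $p\leq k$, where:
\begin{itemize}
\item $G_0$ is embedded in a surface of Euler genus at most $k$, and the \emph{vortices} $G_1,\dots,G_p$ are pairwise vertex-disjoint;
\item there are $p$ closed discs with disjoint interiors, where the $a$-th disc meets $G_0$ exactly in $V(G_0)\cap V(G_a)$, and these \emph{rim vertices} lie on its boundary;
\item each vortex has a path-decomposition $(B_x)$ indexed by its rim vertices in their order around the disc, with $x\in B_x$ and $|B_x|\leq k$.
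\end{itemize}
Let $G_0^+$ be obtained from $G_0$ by joining consecutive rim vertices, and adding in each disc a \emph{hub} adjacent to its rim vertices. This graph embeds in the same surface.

The \emph{torso} at a node $t$ of a tree-decomposition of $G$ is obtained from $G[X_t]$ by making $X_e$ a clique for each edge $e$ at $t$. We use the following version of the Robertson--Seymour structure theorem, due to Diestel, Kawarabayashi, M\"uller and Wollan.

\begin{theorem}[{\cite[Theorem~4]{DKMW}}]\label{structure}
For every graph $H$ there exists $k\geq2$ such that every $H$-minor-free graph has a rooted tree-decomposition with $|X_e|\leq k$ for every edge $e$ of the tree, and with the following property. For each node $t$ there is a set $A_t\subseteq X_t$ of size at most $k$ whose deletion from the torso at $t$ leaves a $k$-nearly embedded graph. Moreover, for each child $t'$ of $t$, the set $X_{tt'}\setminus A_t$ lies in a vortex, or has at most two vertices, or is the vertex set of a 3-cycle bounding a face of $G_0$.
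\end{theorem}

Implied constants in this section depend only on $k$. The idea is to color a prescribed set red and keep all other red vertices away from it. For this we need a layering that places its neighbors in convenient layers.

\begin{lemma}\label{relayer}
Let $K$ be $k$-nearly embedded and $Y\subseteq V(K)$. Then there is a set $R$ with $Y\subseteq R\subseteq V(K)$ and $|R|=O(|Y|+1)$, and a layering $\lambda$ of $K-R$ of width $O(1)$, such that $\lambda$ is constant on what remains of each vortex, and $\lambda(v)\equiv0\pmod6$ for every $v\in N_K(R)$.
\end{lemma}

\begin{proof}
Let $Z$ initially consist of the hubs and $Y\cap V(G_0)$. While two components of $G_0^+[Z]$ are joined by a path of length at most 18 in $G_0^+$, add its vertices to $Z$. Each step reduces the number of components, so finally $|Z|\leq18(|Y|+k)$. Let $R$ be the union of $Y$, $Z\cap V(G_0)$, and the bags $B_x$ of the rim vertices $x\in Z$.

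Form $G^*$ from $G_0^+$ by contracting each component of $G_0^+[Z]$ to a vertex, called a \emph{hole}. Distinct holes are at distance at least 19. By \cite{DMW}, $G^*$ has a layering $\lambda_0$ of width at most $2k+3$. For each hole $q$, let $n_q$ be the multiple of 12 in $[\lambda_0(q)-13,\lambda_0(q)-2]$. For $v\in V(G^*)$ let
\[h_q(v):=n_q+2\max\{0,\dist(v,q)-2\}\ \geq\ \lambda_0(v)+\dist(v,q)-17,\]
and let $h:=\min\{\lambda_0,\min_qh_q\}$. Then $h$ changes by at most 2 along each edge, and $\lambda_0-17\leq h\leq\lambda_0$. So $\lambda:=\lfloor h/2\rfloor$ is a layering of $G^*$ of width $O(1)$. If $\dist(v,q)\leq2$, then $v$ is at distance at least 17 from every other hole, so $h(v)=n_q$. Thus $\lambda$ is a constant multiple of 6 within distance 2 of each hole.

Give each vortex vertex outside $R$ the layer of the hole containing the corresponding hub. This agrees with the values at rim vertices, and defines a layering of $K-R$. A vertex of $N_K(R)$ that is in no vortex is adjacent in $G_0$ to a vertex of $Z$ or to a rim vertex, so it is within distance 2 of a hole. Hence $\lambda\equiv0\pmod6$ on $N_K(R)$.

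It remains to bound the width. In the tree-decomposition of $G^*$, delete the holes, replace each remaining rim vertex $x$ by $B_x$, and then delete $R$. For a vortex vertex $v\notin R$, the rim vertices $x$ with $v\in B_x$ avoid $Z$ and form a path in $G^*$. So we obtain a tree-decomposition of $K-R$. Since $B_x\setminus R$ lies in the layer of $x$, the width grows by a factor of at most $k$.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem~\ref{minor}]
Let $k$ be as in Theorem~\ref{structure}. We prove the following by induction on $|V(G)|$, for constants $\alpha,\beta$ chosen at the end. No implied constant depends on $\alpha$ or $\beta$.
\begin{quote}
Let $G$ be $H$-minor-free with maximum degree at most $\Delta$, and let $Y\subseteq V(G)$ with $|Y|\leq2k\Delta$. Then $G$ has a 3-coloring with clustering $\beta\Delta$ in which $Y$ is red and the red components meeting $Y$ have at most $\alpha|Y|$ vertices in total.
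\end{quote}
The case $Y=\emptyset$ follows from the case $|Y|=1$, so assume that $Y\neq\emptyset$.

\emph{Choosing the torsos.} Take the tree-decomposition $(T,(X_t))$ from Theorem~\ref{structure}. Mark the root and, for each $y\in Y$, one node whose bag contains $y$. Let $M$ be the closure of the marked set under lowest common ancestors, so $|M|=O(|Y|)$. Consider the paths from the non-root nodes of $M$ to their nearest proper ancestors in $M$. Let $R_0$ be the union of $Y$ and the sets $X_e$ for the first and last edges $e$ of these paths. Let $W:=\bigcup_{t\in M}X_t$ and $Y_t:=R_0\cap X_t$. A vertex of $Y_t$ is in the parent bag or has $t$ as its topmost node. So
\[\sum_{t\in M}(|Y_t|+1)\leq|R_0|+(k+1)|M|=O(|Y|).\]
The sets $X_t\setminus R_0$ for $t\in M$ are disjoint, and all neighbors in $W$ of a vertex of $X_t\setminus R_0$ lie in $X_t$.

Each component of $T-M$ has at most two edges to $M$. So each component $D$ of $G-W$ has $|N(D)|\leq2k$, and either $N(D)\subseteq R_0$, or $N(D)\subseteq X_{tt'}$ for some $t\in M$ and child $t'$ of $t$. If $N(D)\not\subseteq R_0$, then this $t$ is unique, and we say that $D$ \emph{hangs from} $t$. Here and below, $N(D)$ is taken in $G$, and $e(\cdot,\cdot)$ counts edges of $G$.

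\emph{Coloring a torso.} Fix $t\in M$. Let $J_t$ be obtained from $G[X_t]$ by making $N(D)$ a clique for each $D$ hanging from $t$. This is a subgraph of the torso with maximum degree at most $k\Delta$. Apply Lemma~\ref{relayer} to the torso minus $A_t$ and the set $Y_t\setminus A_t$, obtaining $R$ and $\lambda$. Let $R_t:=R\cup Y_t$ and $J'_t:=J_t-(A_t\cup R_t)$.

For $v\in V(J'_t)$, let $f(v):=1$ if $v$ is adjacent in $J_t$ to $A_t$. Otherwise let
\[f(v):=\min\Bigl\{1,\ \frac1\Delta\Bigl(e(v,R_t)+\sum_{D:\,v\in N(D)}e(D,R_t)\Bigr)\Bigr\}.\]
Then $f(J'_t)\leq k^2\Delta+k|R_t|=O(\Delta)$. Apply Lemma~\ref{columns} to $J'_t$, $\lambda$ and $f$, with $r=1$, $s=3$ and degree bound $k\Delta$. Color $R_t$ red. Color $Z_t:=(A_t\setminus R_t)\cup\phi^{-1}(0)$ blue, and note that $|Z_t|=O(\Delta)$. Color the other vertices as follows.
\begin{center}
\begin{tabular}{l|cccccc}
$\lambda\bmod6$&0&1&2&3&4&5\\\hline
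$\phi$ odd&green&green&green&red&red&red\\
$\phi\geq2$ even&blue&red&blue&blue&green&blue
\end{tabular}
\end{center}
No edge between two columns is monochromatic. A vertex of $J'_t$ adjacent in $J_t$ to $A_t$ lies in column 0. A vertex of $J'_t$ adjacent in $J_t$ to $R$ has $f\geq1/\Delta$ and $\lambda\equiv0\pmod6$, so it is blue or green. Hence each monochromatic component of $J_t$ lies in $R_t$, or lies in $Z_t$, or lies in one column $j\geq1$ and three consecutive layers. Call those of the last kind \emph{bricks}. Each brick $C$ has $O(\Delta)$ vertices, $f(C)=O(1)$ and $|N^-(C)|=O(1)$.

\emph{Assigning components to bricks.} Call a component $D$ of $G-W$ \emph{rainbow} if $N(D)$ has all three colors. We assign each rainbow $D$ hanging from $t$ to a brick $C$ meeting $N(D)$, at \emph{cost} $e(D,N(D)\setminus V(C))$. We shall ensure that each brick has total cost $O(\Delta)$.

The set $N(D)$ is a clique of $J_t$ with a green vertex. So it avoids $A_t$, and the largest column $j$ that it meets is positive.

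First suppose that the vertices of $N(D)$ in column $j$ have one color. They lie in one brick $C$, and we assign $D$ to it. The cost is at most $e(D,R_t)+e(D,N^-(C))$. Since $f<1$ on $C$, the total of all such costs for $C$ is at most $\Delta f(C)+\Delta|N^-(C)|=O(\Delta)$.

Otherwise $N(D)$ has two vertices $y,z$ of different colors in column $j$, and they lie in consecutive layers. By Lemma~\ref{relayer}, $N(D)$ avoids $R$ and is not contained in a vortex. By Theorem~\ref{structure}, $N(D)=\{x,y,z\}$ bounds a face of $G_0$. Column $j$ has only two colors in these two layers, so $x$ is in column $j-1$. Let $C$ and $C'$ be the bricks containing $y$ and $z$.

We claim that each pair $C,C'$ arises from $O(1)$ such faces. There are $O(1)$ choices of $x\in N^-(C)$; fix one. The bricks $C$ and $C'$ share no layer, so no vortex meets both. For each of them, take its vertices in $G_0$ together with the hubs of the vortices that it meets. This gives two disjoint connected subgraphs of $G_0^+-x$. At most $k$ of the faces in question contain a vortex disc. If there are $n$ others, then adding a vertex in each gives a $K_{3,n}$ minor embedded in the surface. So $n\leq2k+2$ by Euler's formula, proving the claim.

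Let $\Gamma$ be the adjacency graph of the bricks of $J_t$. Replace vertices by their bricks in the tree-decomposition witnessing the width of $\lambda$, and put each brick $C$ in layer $\lfloor\min\lambda(V(C))/3\rfloor$. This shows that $\Gamma$ has layered treewidth $O(1)$. A graph of layered treewidth $w$ is $3w$-degenerate, since in each subgraph some vertex has its whole neighborhood in one bag. So $\Gamma$ has an orientation with out-degrees $O(1)$. Assign $D$ to the tail of the edge $CC'$. The components at one face cost at most $3\Delta$ together, so again each brick has total cost $O(\Delta)$.

\emph{Completing the coloring.} The colorings of the sets $X_t$ agree, since they overlap only in $R_0$. Let $D$ be a component of $G-W$.

If $D$ is not rainbow, choose a color missing from $N(D)$. Apply induction to $D$, with this color in place of red, and with the at most $2k\Delta$ vertices adjacent to $N(D)$ as the prescribed set. Then no monochromatic edge leaves $D$.

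If $D$ is assigned to a brick $C$, apply induction to the subgraph induced by $V(D)\cup(N(D)\cap V(C))$, which is smaller than $G$. Use the color of $C$ in place of red. The prescribed set consists of $N(D)\cap V(C)$ and the vertices of $D$ adjacent to $N(D)\setminus V(C)$. Its size is at most $2k\Delta$, and at most $k+1$ times the cost of $D$. No vertex of $N(D)\setminus V(C)$ has the color of $C$, so every monochromatic edge leaving $D$ ends in $C$.

The red components meeting $Y$ now lie in $\bigcup_{t\in M}R_t$, which has $O(|Y|)$ vertices. This determines $\alpha$. A monochromatic component meeting $W$ lies in this union, or in some $Z_t$, or in a brick together with $\alpha\cdot O(\Delta)$ vertices of the components assigned to it. This determines $\beta$. Every other monochromatic component has at most $\beta\Delta$ vertices by induction.
\end{proof}

\section{Further Work}

Two questions remain open. First, Theorem~\ref{surface} is optimal in $\Delta$ but gives no explicit dependence on the Euler genus, whereas Corollary~\ref{examples} is linear in both. We do not know the optimal joint dependence.

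Second, the bound of Dujmovi\'c et al.~\cite{DEMWW} only requires that each set of 11 consecutive layers induces a graph of bounded treewidth. Lemma~\ref{columns} uses a single tree-decomposition for all the layers. It would be interesting to know whether clustering $O(\Delta)$ is attainable under the weaker assumption.

\begin{thebibliography}{99}\small
\bibitem{ADOV} N.~Alon, G.~Ding, B.~Oporowski and D.~Vertigan. Partitioning into graphs with only small components. \emph{J. Combin. Theory Ser. B} 87, 2003.
\bibitem{BCLR} S.~N.~Bhatt, F.~R.~K.~Chung, F.~T.~Leighton and A.~L.~Rosenberg. Universal graphs for bounded-degree trees and planar graphs. \emph{SIAM J. Discrete Math.} 2, 1989.
\bibitem{DKMW} R.~Diestel, K.~Kawarabayashi, T.~M\"uller and P.~Wollan. On the excluded minor structure theorem for graphs of large tree-width. \emph{J. Combin. Theory Ser. B} 102, 2012. arXiv:0910.0946.
\bibitem{DO} G.~Ding and B.~Oporowski. Some results on tree decomposition of graphs. \emph{J. Graph Theory} 20, 1995.
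\bibitem{DEW} V.~Dujmovi\'c, D.~Eppstein and D.~R.~Wood. Structure of graphs with locally restricted crossings. \emph{SIAM J. Discrete Math.} 31, 2017.
\bibitem{DEMWW} V.~Dujmovi\'c, L.~Esperet, P.~Morin, B.~Walczak and D.~R.~Wood. Clustered 3-colouring graphs of bounded degree. \emph{Combin. Probab. Comput.} 31, 2022. arXiv:2002.11721.
\bibitem{DJMNW} V.~Dujmovi\'c, G.~Joret, P.~Morin, S.~Norin and D.~R.~Wood. Orthogonal tree decompositions of graphs. \emph{SIAM J. Discrete Math.} 32, 2018.
\bibitem{DMW} V.~Dujmovi\'c, P.~Morin and D.~R.~Wood. Layered separators in minor-closed graph classes with applications. \emph{J. Combin. Theory Ser. B} 127, 2017.
\bibitem{Dvorak} Z.~Dvo\v r\'ak. Clustered coloring of $(\text{path}+2K_1)$-free graphs on surfaces. \emph{J. Combin. Theory Ser. B}, 2025.
\bibitem{EJ} L.~Esperet and G.~Joret. Colouring planar graphs with three colours and no large monochromatic components. \emph{Combin. Probab. Comput.} 23, 2014.
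\bibitem{KMRV} J.~Kleinberg, R.~Motwani, P.~Raghavan and S.~Venkatasubramanian. Storage management for evolving databases. \emph{Proc. 38th FOCS}, 1997.
\bibitem{LO} C.-H.~Liu and S.~Oum. Partitioning $H$-minor free graphs into three subgraphs with no large components. \emph{J. Combin. Theory Ser. B} 128, 2018.
\bibitem{LW} C.-H.~Liu and D.~R.~Wood. Clustered coloring of graphs with bounded layered treewidth and bounded degree. arXiv:2209.12327, 2022.
\bibitem{Shahrokhi} F.~Shahrokhi. New representation results for planar graphs. \emph{Proc. 29th EuroCG}, 2013.
\bibitem{Survey} D.~R.~Wood. Defective and clustered graph colouring. \emph{Electron. J. Combin.}, Dynamic Survey DS23, 2018.
\end{thebibliography}
\end{document}
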